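\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\St}{\mathbb{S}^2}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Spaces of pseudoholomorphic spheres]{Stability and instability results for spaces of pseudoholomorphic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Segal, the spaces of holomorphic and of continuous maps from $\St$ to $\CP^n$ have the same homotopy groups in a range that grows with the degree. We show that this remains true for all tame almost complex structures on $\CP^n$ if and only if $n\le2$. In higher dimensions the theorem survives perturbations of the standard structure that are small in $C^1$, uniformly in the degree. It can be destroyed by smooth perturbations that are small in $C^{0,\alpha}$, for any $\alpha<1$. More precisely, we construct a compatible structure for which all simple spheres are regular, while the number of connected components exceeds a prescribed bound in every degree. The construction applies to every closed symplectic manifold of dimension at least six that contains an embedded symplectic sphere of positive Chern number.
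\end{abstract}

\maketitle

\section{Introduction and main results}

Pseudoholomorphic spheres in a closed symplectic manifold $(X,\omega)$ of dimension $2n$ are the smooth solutions $u\colon\St\to X$ of the Cauchy--Riemann equation
\[
\dbar_Ju=\tfrac12\,(du+J\circ du\circ j)=0.
\]
Here $j$ is the complex structure of $\St=\C\cup\{\infty\}$, and $J$ is a smooth almost complex structure on $X$. One calls $J$ tame if $\omega(\cdot,J\cdot)$ is positive definite, and compatible if this form is also symmetric. Both classes are contractible \cite{Gromov}, which is why suitable counts of solutions do not depend on $J$. We are concerned with the topology of the solution spaces themselves.

The basic example is $X=\CP^n$ with the Fubini--Study form and its standard complex structure $J_0$. Let $\Map_d$ be the connected space of continuous maps $\St\to\CP^n$ of degree $d\ge1$, and let
\[
\Hol_d(J)=\{u\in\Map_d:\ u\text{ is smooth and }\dbar_Ju=0\}.
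\]
A superscript $*$ indicates the constraint $u(\infty)=p$ for a fixed base point $p$. Segal \cite{Segal} proved that for $J=J_0$ the inclusions
\begin{equation}\label{eq:segal}
\Hol_d(J)\to\Map_d\quad\text{and}\quad\Hol^*_d(J)\to\Map^*_d\quad\text{are $(2n-1)d$-connected.}
\end{equation}
Stability results of this type are also known for Grassmannians, flag manifolds and toric varieties, see e.g.\ \cite{Kirwan,BHMM,Guest}. Their proofs use algebraic descriptions of holomorphic maps, which are unavailable if $J$ is not integrable.

Cohen, Jones and Segal \cite{CJS} related stability to Morse and Floer theory. This point of view raises the question whether \eqref{eq:segal}, or at least its analogue in some range tending to infinity with $d$, holds for every compatible $J$. The question was taken up by Miller \cite{Miller}. He showed that for compatible $J$ on $\CP^2$ the based inclusion is surjective on homology in degrees up to $3d-3$; see \cite{Miller2} for domains of higher genus. To our knowledge, neither injectivity for $n=2$ nor the case $n\ge3$ has been settled.

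We begin with the cases in which the answer is positive.

\begin{theorem}[Stability]\label{thm:1}
For every $n$ there is $\eps_n>0$ with the following property. Suppose that $J$ is a tame structure on $\CP^n$ and that
\[
n\le2\qquad\text{or}\qquad\|J-J_0\|_{C^1}<\eps_n.
\]
Then for every $d\ge1$ there is a homotopy equivalence $\Hol_d(J)\simeq\Hol_d(J_0)$ that commutes up to homotopy with the inclusions into $\Map_d$. The same is true for based maps. In particular, \eqref{eq:segal} holds.
\end{theorem}

In both cases $J$ is joined to $J_0$ by a path along which no stable map of genus zero is obstructed, whatever its degree. For $n=2$ this comes from automatic transversality \cite{Gromov,HLS,IS}, which is also used in \cite{Miller}. Near $J_0$ it comes from positive bisectional curvature. The spaces $\Hol_d$ are not compact, so we carry out the deformation in their Gromov compactifications.

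For $n\ge3$ the smallness assumption cannot be dropped, and the $C^1$ norm cannot be replaced by a weaker H\"older norm. We call $J$ \emph{regular} if the linearized equation is surjective at every simple $J$-holomorphic sphere.

\begin{theorem}[Failure of stability]\label{thm:2}
Suppose $n\ge3$, $0<\alpha<1$ and $\eps>0$, and let $\{N_d\}_{d\ge1}$ be any sequence of positive integers. Then there is a smooth, compatible and regular structure $J$ on $\CP^n$ with $\|J-J_0\|_{C^{0,\alpha}}<\eps$ such that, for every $d\ge1$, each of $\Hol_d(J)$ and $\Hol_d^*(J)$ has at least $N_d$ connected components.
\end{theorem}

Thus stability already fails for $\pi_0$, and it fails in all degrees for one and the same $J$. For a projective variety, by contrast, B\'ezout's theorem bounds the number of components exponentially in the degree.

The additional components are produced near a single line, and the argument is not specific to $\CP^n$. For $B\in H_2(X;\mathbb Z)$ let $\M_B(J)$ be the space of $J$-holomorphic spheres in the class $B$, modulo reparametrization. A \emph{spherical component} is an open and closed subset of $\M_B(J)$ that consists of simple curves with surjective linearization and is diffeomorphic to a sphere.

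\begin{theorem}[Spherical components]\label{thm:3}
Let $(X,\omega)$ be closed of dimension $2n\ge6$, let $J_0$ be compatible, and let $L\subset X$ be an embedded $J_0$-holomorphic sphere with $c=c_1(TX)[L]\ge1$. For $\alpha$, $\eps$ and $\{N_d\}$ as above there is a smooth, compatible and regular $J$ with $\|J-J_0\|_{C^{0,\alpha}}<\eps$ such that, for every $d\ge1$, the space $\M_{d[L]}(J)$ has at least $N_d$ spherical components. Their dimension is $2(cd+n-3)$.
\end{theorem}

Every embedded symplectic sphere is holomorphic for some compatible $J_0$. To prove Theorem~\ref{thm:3}, we first make the structure integrable near $L$, with a summand $\OO(-2)$ in the normal bundle. Spheres of all degrees then occur in smooth obstructed families. One component of the obstruction is distinguished by the holomorphic two-form of $T^*L$, a mechanism familiar from \cite{LP,KL}. A suitable perturbation turns this component into a positive definite quadratic expression minus a constant, and so cuts out a small sphere.

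It is known from dynamics that infinitely degenerate families can produce arbitrarily fast growth \cite{Kaloshin}. Here, however, regularity of $J$ forces us to destroy every such family. We do so one degree at a time, and keep the integrable structure on thinner and thinner sets that still contain curves of all higher degrees.

The structures in Theorem~\ref{thm:2} are regular, but we do not show that stability fails on a residual subset of some open set of structures. Nor do we treat domains of positive genus.

\subsection*{Outline of the paper}
Section~\ref{sec:convex} contains the transversality results and the proof of Theorem~\ref{thm:1}. In Section~\ref{sec:model} we describe the local model and its holomorphic spheres. In Section~\ref{sec:components} we deduce Theorems~\ref{thm:2} and~\ref{thm:3} from a perturbation result, Proposition~\ref{prop:birth}, which is proved at the end of that section. The Appendix supplies a topological lemma and the insertion of the model into $X$.

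\subsection*{Notation and preliminaries}
Spaces of almost complex structures carry the $C^\infty$ topology unless a norm is specified. For a torsion-free connection $\nabla$, the linearization at a $J$-holomorphic sphere $u$ is
\begin{equation}\label{eq:lin}
D_u\xi=\tfrac12\bigl(\nabla\xi+J\,\nabla\xi\circ j+(\nabla_\xi J)\,du\circ j\bigr),
\end{equation}
acting from $W^{1,q}$ to $L^q$ with $q>2$. We call $u$ regular if $D_u$ is onto. For a stable map the operator acts on fields that match at the nodes. If a marked point is constrained, it acts on fields that also vanish there. With this convention we define spherical components of $\M^*_B(J)$, the space of based spheres modulo affine reparametrizations. By compactness and the implicit function theorem, any finite collection of spherical components persists under small perturbations of $J$.

Besides Gromov compactness and positivity of intersections, for which we refer to \cite{MS}, we use two standard results.

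\medskip
\noindent\textbf{(T)} (Transversality, \cite[Section~3.2]{MS}, \cite[Section~4.1]{Wendl}.) \emph{Let $J$ be compatible and $V\subset X$ closed. Then $J$ is a limit of compatible structures that agree with $J$ on $V$ and for which every simple sphere not contained in $V$ is regular.}

\medskip
\noindent\textbf{(G)} (Unobstructed gluing with a parameter, \cite{FO,HWZ}; see also \cite[Chapters~5 and~10]{MS}.) \emph{Let $\{J_t\}_{t\in[0,1]}$ be a smooth path of tame structures. Let $\overline M$ be the compact metrizable space of pairs $(t,f)$, where $f$ is an isomorphism class of $J_t$-holomorphic stable maps of genus zero in a fixed homology class. Assume that there is either no marked point, or one marked point with prescribed image. If $f$ is regular for $J_{t_0}$ and has $k$ nodes, then $(t_0,f)$ has an open neighborhood homeomorphic to}
\[
I\times\bigl(U/\Aut(f)\bigr),\qquad I\subset[0,1]\ \text{\emph{open}},\quad U\subset\R^m\times\C^k\ \text{\emph{open}}.
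\]
\emph{The first coordinate is $t$, and the domain is smooth exactly where all $k$ gluing parameters are nonzero.}

\section{Unobstructed structures and proof of Theorem~\ref{thm:1}}\label{sec:convex}

Following the terminology of algebraic geometry, we call $J$ \emph{convex} if, for every $J$-holomorphic sphere $u$ and every $\zeta\in\St$, the restriction of $D_u$ to fields with $\xi(\zeta)=0$ is onto. Equivalently, $D_u\xi$ and $\xi(\zeta)$ can be prescribed independently. The condition includes multiple covers. It always holds at constant maps, since $H^1(\OO(-1))=0$.

\begin{lemma}[Low dimensions]\label{lem:low}
For $n\le2$, every tame structure on $\CP^n$ is convex.
\end{lemma}

\begin{lemma}[Small perturbations]\label{lem:small}
There is $\delta_n>0$ such that every structure $J$ on $\CP^n$ with $\|J-J_0\|_{C^1}<\delta_n$ is tame and convex.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:low}]
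A real-linear Cauchy--Riemann operator on a line bundle of degree $k\ge0$ over $\St$ is onto, even on sections that vanish at a given point \cite{HLS}. Indeed, its index is $2k+2$, and by the similarity principle an element of the kernel is determined by its values at any $k+1$ points. This settles $n=1$. Now let $n=2$, let $u$ have degree $d\ge1$, and let $Z$ be the divisor of zeros of $du$.

\medskip
\noindent\textbf{Step~1}: \textit{We have $\deg Z\le2d-2$.}

Choose a point $x$ outside the image of $u$. By \cite{Gromov}, the $J$-holomorphic lines through $x$, with $x$ removed, are the fibers of a submersion $\rho\colon\CP^2\setminus\{x\}\to\St$. None of these lines contains the image of $u$, so $\rho\circ u$ has finite fibers. Its local degree at $\zeta$ is the local intersection number of $u$ with the line through $x$ and $u(\zeta)$. By positivity of intersections, this number is at least $1+\operatorname{ord}_\zeta du$.

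In particular, $\rho\circ u$ is open and has degree $d$. By Sto\"ilow's theorem, an open map between closed surfaces with finite fibers is a branched covering. The Riemann--Hurwitz formula gives the claim.

\medskip
\noindent\textbf{Step~2} (Conclusion):
By \cite{IS}, the image of $du$ extends to a line subbundle $T_u\cong T\St\otimes\OO(Z)$ of $u^*T\CP^2$, and $D_u$ induces Cauchy--Riemann operators on $T_u$ and on the quotient $N_u$. We have
\[
\deg T_u\ge2\qquad\text{and}\qquad\deg N_u=3d-2-\deg Z\ge d.
\]
Hence both operators are onto on sections that vanish at $\zeta$. Solving first in $N_u$ and then in $T_u$ gives the same for $D_u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Put $\delta=\|J-J_0\|_{C^1}$. Tameness is clear for small $\delta$. Constants below depend only on $n$.

Let $\nabla$ be the Levi-Civita connection of the Fubini--Study metric. For a $J$-holomorphic sphere $u$ consider the Hermitian bundle $F=(u^*T\CP^n,J_0)$, with the holomorphic structure $\dbar$ given by the $(0,1)$-part of $u^*\nabla$. The endomorphism $\Psi=\frac12(1-J_0J)$ satisfies $\Psi J=J_0\Psi$ and $\|\Psi-1\|_{C^1}\le C\delta$. Therefore \eqref{eq:lin} gives
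\[
\Psi D_u\Psi^{-1}=\dbar+A,\qquad|A|\le C\delta\,|du|,
\]
where $A$ is real-linear of order zero.

In a conformal coordinate $x_1+ix_2$ the curvature of $F$ is
\[
R(\partial_1u,\partial_2u)=R(\partial_1u,J_0\partial_1u)+O\bigl(\delta|\partial_1u|^2\bigr).
\]
Since $\CP^n$ has positive holomorphic bisectional curvature, the curvature endomorphism of $F$ is bounded below by $c_0|du|^2$, with $c_0>0$, once $\delta$ is small.

To impose the constraint, we pass to $F\otimes\OO(-\zeta)$. In a unitary frame of $\OO(-\zeta)$ this multiplies the antilinear part of $A$ by a function of modulus one, so the bound on $A$ is unchanged. The bundle $T\St\otimes\OO(-\zeta)$ has degree one, and we give it constant positive curvature. For $(0,1)$-forms $\eta$ with values in $F\otimes\OO(-\zeta)$, the Bochner--Kodaira identity now yields
\[
\|\dbar^*\eta\|_{L^2}^2\ge c_1\int_{\St}\bigl(1+|du|^2\bigr)|\eta|^2,
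\qquad\text{whereas}\qquad
\|A^*\eta\|_{L^2}^2\le C^2\delta^2\int_{\St}|du|^2|\eta|^2,
\]
with $c_1>0$. If $C^2\delta^2<c_1$, the adjoint has trivial kernel and the twisted operator is onto. Thus $D_u\xi=\beta$, $\xi(\zeta)=0$ is solvable for every $\beta$ supported away from $\zeta$. Such $\beta$ are dense in $L^q$ and the range is closed, so the problem is solvable for all $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
\textbf{Step~1} (A convex path):
If $n\le2$, we join $J_0$ to $J_1=J$ by any smooth path of tame structures. If $J$ is $C^1$-close to $J_0$, then $H=\log(-J_0J)$ anticommutes with $J_0$, and we take $J_t=J_0\exp(tH)$. This path satisfies $\|J_t-J_0\|_{C^1}\le C\eps_n$. For small $\eps_n$, Lemmas~\ref{lem:low} and~\ref{lem:small} show in either case that all $J_t$ are tame and convex. So are the structures $j\oplus J_t$ on $\St\times\CP^n$.

\medskip
\noindent\textbf{Step~2} (Regularity of stable maps):
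For a convex structure every stable map of genus zero is regular, even with one constrained marked point. To see this, root the tree of components at the one carrying the marked point, or anywhere if there is none. Solve the linearized equation on one component after another, moving away from the root. On each component at most one value has to be prescribed, which convexity allows.

\medskip
\noindent\textbf{Step~3} (Conclusion):
Let $\overline M$ be the space in (G) for the path $j\oplus J_t$ and the class of bidegree $(1,d)$, without marked points. A stable map in this class with smooth domain is the graph of a unique element of $\Hol_d(J_t)$. These maps form the subspace
\[
M=\{(t,u):\ t\in[0,1],\ u\in\Hol_d(J_t)\}\subset\overline M .
\]
By Step~2 and (G), the pair $(\overline M,M)$ is locally a product over $[0,1]$. Lemma~\ref{lem:retract} in the Appendix shows that $\Hol_d(J_0)$ and $\Hol_d(J_1)$ are both deformation retracts of $M$. Their inclusions into $\Map_d$ are restrictions of the continuous map $(t,u)\mapsto u$, which proves the claim. For based maps we use one marked point with image $(\infty,p)$. Finally, \eqref{eq:segal} follows from Segal's theorem for $J_0$.
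\end{proof}

\section{An obstructed local model}\label{sec:model}

From now on $X$, $J_0$, $L$ and $c\ge1$ are as in Theorem~\ref{thm:3}. We identify $L$ with $\CP^1$, write $K=T^*L\cong\OO(-2)$, and consider the total spaces
\[
S=\OO(c)\oplus\OO^{\,n-3}\quad\subset\quad Y=K\oplus\OO(c)\oplus\OO^{\,n-3}.
\]
Let $\pi$ be the projection onto the zero section $L$, and $J_Y$ the complex structure of $Y$.

\begin{lemma}[Insertion of the model]\label{lem:insert}
A neighborhood of $L$ in $Y$ can be identified with a neighborhood of $L$ in $X$ so that the following holds. There are compatible structures on $X$, arbitrarily close to $J_0$ in $C^{0,\alpha}$, that equal $J_Y$ near $L$.
\end{lemma}

The proof is given in the Appendix. If $v$ is a nonconstant holomorphic sphere in $Y$, then $\pi_v=\pi\circ v$ has some degree $d\ge1$. Since $\pi_v^*K$ has no nonzero holomorphic section, $v$ lies in $S$. Along $S$ we have the holomorphic splitting $TY=TS\oplus\pi^*K$. The bundle $v^*TS$ is an extension of $\OO(2d)$ by $\OO(cd)\oplus\OO^{n-3}$, so that $H^1(v^*TS)=0$.

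It follows that the parametrized spheres of degree $d$ form a complex manifold $W_d$ with tangent space $\ker D_v=H^0(v^*TS)$. The cokernels of $D_v$ form a vector bundle $\Ob$ over $W_d$, and
\begin{equation}\label{eq:dim}
\dim_\C W_d=(c+2)d+n-1,\qquad\Ob_v=H^1(\pi_v^*K),\qquad\dim_\C\Ob_v=2d-1 .
\end{equation}

We call $v\in W_d$ \emph{good} if it is simple and immersed. Fix a point $p\in L$. An open set $O\subset Y$ is called \emph{$d$-rich} if it contains good spheres through $p$ of every degree $\ge d$.

\begin{lemma}[Curves in thin neighborhoods]\label{lem:rich}
Let $\Gamma$ be a union of good spheres through $p$ of the degrees $d,d+1,\dots,2d-1$. Then every open neighborhood of $\Gamma$ is $d$-rich. In particular, every open neighborhood of $L$ is $1$-rich.
\end{lemma}

\begin{proof}
\textbf{Step~1}: \textit{Good spheres are dense in $W_e$ for every $e\ge1$.}

Keep $\pi_v$ fixed and vary the component $s_1\in H^0(\pi_v^*\OO(c))$ of $v$. This bundle has degree $ce\ge e$. Hence a generic $s_1$ takes distinct values at the $e$ points of a given regular fiber of $\pi_v$, which makes $v$ simple. A generic $s_1$ also has nonzero derivative, in a pulled back frame, at the finitely many critical points of $\pi_v$. This makes $v$ immersed.

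\medskip
\noindent\textbf{Step~2} (Adding degrees):
Use affine coordinates $(z,s)\in\C\times\C^{n-2}$ on $S\setminus\pi^{-1}(\infty)$, with $p$ at the origin. The translations of $\C^{n-1}$ extend to a holomorphic action on $S$. A sphere of degree $e$ is given by a rational function $z$ of degree $e$, a rational function $s_1$ whose polar divisor is at most $c$ times that of $z$, and constants $s_2,\dots,s_{n-2}$.

Let $v_1$ and $v_2$ be spheres through $p$ of degrees $e_1$ and $e_2$, parametrized so that $v_1(\infty)=v_2(0)=p$. For small $r>0$ the formula
\[
v_r(\zeta)=v_1(\zeta/r)+v_2(r\zeta)
\]
defines a sphere of degree $e_1+e_2$, because the two summands have no common poles. As $r\to0$, the second summand tends to zero uniformly for $|\zeta|\le1$, and the first does so for $|\zeta|\ge1$. Thus the image of $v_r$ lies in any given neighborhood of the images of $v_1$ and $v_2$, and $v_r(1)\to p$. Step~1 and a small translation turn $v_r$ into a good sphere through $p$.

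Every integer $\ge d$ is a sum of integers in $[d,2d-1]$, so the lemma follows by induction.
\end{proof}

\section{Spherical components and proofs of Theorems~\ref{thm:2} and~\ref{thm:3}}\label{sec:components}

Each good sphere can be turned into a spherical component by a perturbation of arbitrarily small size and support.

\begin{proposition}\label{prop:birth}
Let $v_0\in W_d$ be good. Suppose that its image lies in the model neighborhood, and that the compatible structure $J$ equals $J_Y$ near this image. Let $G\subset X$ be an open set that meets the image of $v_0$. Then there are compatible structures $J'$, arbitrarily close to $J$ and equal to $J$ outside a compact subset of $G$, such that $\M_{d[L]}(J')$ has a spherical component of dimension $2(cd+n-3)$ in any prescribed neighborhood of $[v_0]$.

If $v_0(\infty)=p$ and $cd\ge3$, the same holds for $\M^*_{d[L]}(J')$, with dimension $2(cd-2)$.
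\end{proposition}

We postpone the proof and first derive the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Fix Riemannian metrics on $X$ and $\St$, and put $a=\omega[L]$. We call $J$ \emph{$d$-regular} if every $J$-holomorphic sphere $u$ with the following properties is regular: its area is at most $da$, it satisfies $\|du\|_\infty\le d$, and there is a point $\zeta$ with
\[
\dist\bigl(u(\zeta),u(\zeta')\bigr)\ge d^{-1}\dist(\zeta,\zeta')\qquad\text{for all }\zeta'\in\St .
\]
These conditions on $u$ are closed, and the gradient bound gives compactness by elliptic regularity. Hence $d$-regularity is an open condition on $J$. This exhaustion is due to Taubes, see \cite[Section~3.2]{MS}. Every simple sphere satisfies the conditions for large $d$, so a structure that is $d$-regular for all $d$ is regular.

Fix a complete metric on the space of compatible structures. We construct structures $J^{(d)}$, open sets $O_d$, and nested closed balls $\mathcal B_d$ with center $J^{(d)}$ and radius in $(0,2^{-d}]$, such that:
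\begin{enumerate}
\item[(a)] $J^{(d)}=J_Y$ on $O_d$, and $O_d$ is $(d+1)$-rich;
\item[(b)] if $d\ge1$, every $J\in\mathcal B_d$ is $d$-regular, and $\M_{d[L]}(J)$ has at least $N_d$ spherical components.
\end{enumerate}
Lemmas~\ref{lem:insert} and~\ref{lem:rich} provide $J^{(0)}$ and $O_0$. We may assume that all elements of $\mathcal B_0$ are $\eps$-close to $J_0$ in $C^{0,\alpha}$. Suppose now that $d\ge1$ and that stage $d-1$ is complete.

\medskip
\noindent\textbf{Step~1} (Reserving curves for later stages):
Since $O_{d-1}$ is $d$-rich, it contains good spheres through $p$ of the degrees $d+1,\dots,2d+1$. Let $\Gamma$ be their union.

\medskip
\noindent\textbf{Step~2} (Creating components in degree $d$):
The set $O_{d-1}$ also contains a good sphere of degree $d$. Since $\dim_\C W_d>3$, it contains $N_d$ of them with distinct images. Each of these meets the others, and $\Gamma$, in finitely many points. We may therefore choose disjoint balls, one meeting each of the $N_d$ spheres, whose closures avoid $\Gamma$ and the remaining spheres.

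Apply Proposition~\ref{prop:birth} in these balls one after another. Each perturbation is taken so small that the components already obtained persist. This gives a structure $J'$ in the interior of $\mathcal B_{d-1}$ that equals $J_Y$ near $\Gamma$ and has $N_d$ distinct spherical components in the class $d[L]$.

\medskip
\noindent\textbf{Step~3}: \textit{There is a closed neighborhood $V$ of $\Gamma$, on which $J'=J_Y$, that contains no nonconstant holomorphic sphere of area at most $da$.}

Otherwise, Gromov compactness would give such a sphere with image in $\Gamma$. It would cover one of the irreducible components of $\Gamma$. This is impossible, since each of them has area at least $(d+1)a$.

\medskip
\noindent\textbf{Step~4} (Regularization):
By (T) there is a small perturbation $J^{(d)}$ of $J'$, equal to $J'$ on $V$, for which all simple spheres not contained in $V$ are regular. By Step~3, $J^{(d)}$ is $d$-regular. We may assume that it lies in the interior of $\mathcal B_{d-1}$ and retains the $N_d$ spherical components. Both properties in (b) are open, so they hold on a small ball $\mathcal B_d\subset\mathcal B_{d-1}$. Let $O_d$ be the interior of $V$. Then (a) follows from Lemma~\ref{lem:rich}, which completes stage $d$.

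\medskip
\noindent\textbf{Step~5} (Conclusion):
The balls $\mathcal B_d$ have a common point $J$. It is smooth and compatible, and it has the properties in (b) for every $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $L\subset\CP^n$ be a line through the base point $p$, so that $c=n+1\ge4$. We run the preceding construction with one addition. The good spheres of degree $d$ through $p$ move in a family of positive dimension. So in Step~2 we can choose $N_d$ further ones, and apply the based version of Proposition~\ref{prop:birth} to them. The resulting components persist like the others, and we include them in (b).

For the limit $J$, both $\M_{d[L]}(J)$ and $\M^*_{d[L]}(J)$ contain $N_d$ disjoint nonempty sets that are open and closed. Their preimages are such sets in $\Hol_d(J)$ and $\Hol^*_d(J)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:birth}]
We remove reparametrizations by requiring three fixed points of $\St$ to be mapped to three local complex hypersurfaces transverse to $v_0$. As $v_0$ is simple, this defines a slice. Its intersection $\W$ with a small neighborhood of $v_0$ in $W_d$ is a chart of $\M_{d[L]}(J)$. By \eqref{eq:dim},
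\begin{equation}\label{eq:index}
m:=\dim_\R\W-\operatorname{rank}_\R\Ob=2(cd+n-3)>0 .
\end{equation}
We first construct a section of $\Ob$ over $\W$ that vanishes transversally along an $m$-sphere. We then realize it by a perturbation of $J$.

\medskip
\noindent\textbf{Step~1} (Sections of the obstruction bundle):
Write the area form of $L$ as $\sigma=\varrho\,dz\wedge d\bar z$. Let $\theta=\varrho\,d\bar z\otimes dz$ be the corresponding $K$-valued $(0,1)$-form, pulled back to $S$. A smooth function $f\colon S\to\C$ defines the section
\[
o_f(v)=[\,v^*(f\theta)\,]\in H^1(\pi_v^*K)=\Ob_v .
\]
By Serre duality, $\Ob_v^*=H^0(T^*\St\otimes\pi_v^*TL)$. This space contains $d\pi_v\neq0$, so each of its elements has the form $h\,d\pi_v$ with $h$ meromorphic. The pairing is
\begin{equation}\label{eq:pairing}
\langle o_f(v),h\,d\pi_v\rangle=\int_{\St}h\,(f\circ v)\,\pi_v^*\sigma .
\end{equation}
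In particular, $\lambda=\re\langle\,\cdot\,,d\pi_v\rangle$ is a nowhere vanishing real functional on $\Ob$. We fix a splitting $\Ob=\R\oplus\ker\lambda$ and write $o_f=(\lambda(o_f),o_f')$.

\medskip
\noindent\textbf{Step~2} (Choice of $f$):
All but finitely many points of the image of $v_0$ have a single preimage, at which $d\pi_{v_0}\ne0$. Choose such a point in $G\setminus\{p\}$. Around it there is a polydisc in $S\cap G$, with holomorphic coordinates $(z,y)\in\C\times\C^{n-2}$, such that $z$ comes from $L$ and $v_0$ crosses the polydisc once, along $\{y=0\}$.

Let $\chi(z)\ge0$ be a nonzero cut-off function, and let $\tilde\chi(y)$ be a cut-off function equal to one near $y=0$. We take $\chi\tilde\chi$ compactly supported in the polydisc. Let $g(z,y)$ be smooth, real valued and real-linear in $y$. For $\mu\ge0$ put
\[
f_\mu(z,y)=\chi(z)\,\tilde\chi(y)\,\bigl(|y|^2-\mu+i\,g(z,y)\bigr),\qquad o_\mu=o_{f_\mu}.
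\]
After shrinking $\W$, each $v\in\W$ crosses the support of $\chi\tilde\chi$ in a single holomorphic graph $y=y_v(z)$, along which $\tilde\chi=1$. By \eqref{eq:pairing},
\begin{equation}\label{eq:square}
\lambda\bigl(o_\mu(v)\bigr)=Q(v)-\mu\int\chi\,\sigma,\qquad\text{where}\quad Q(v)=\int\chi\,|y_v|^2\,\sigma .
\end{equation}

For $\xi\in T_{v_0}\W$ let $\dot y_\xi$ be the derivative of $y_v$ in the direction $\xi$. Suppose that $\dot y_\xi$ vanishes on an open set. Since $v_0$ is immersed, the normal part of $\xi$ is a holomorphic section of the normal bundle, and it then vanishes identically. So $\xi$ is an infinitesimal reparametrization, and the slice condition gives $\xi=0$. Consequently $Q$ has a nondegenerate minimum $Q(v_0)=0$.

\medskip
\noindent\textbf{Step~3}: \textit{For a suitable $g$, the derivative of $o_0'$ at $v_0$ is onto.}

We have $o_0(v_0)=0$, and the term $|y|^2$ does not contribute to the derivative there. By \eqref{eq:pairing}, this derivative is the map $\Lambda_g\colon T_{v_0}\W\to\ker\lambda$ given by
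\[
\re\langle\Lambda_g\xi,h\,d\pi_{v_0}\rangle=-\int\chi\,(\im h)\,g(z,\dot y_\xi)\,\sigma .
\]
Here $h$ is regarded as a holomorphic function of $z$ on the disc $\{y=0\}$. The map $\Lambda_g$ depends linearly on $g$. Choose $g$ so that its rank is maximal, and suppose that it is not onto $\ker\lambda$.

Then its range is annihilated by $\re\langle\,\cdot\,,h\,d\pi_{v_0}\rangle$ for some $h$ that is not a real constant. In particular, $\im h$ vanishes on no open set. By \eqref{eq:index} there is also $\xi\neq0$ with $\Lambda_g\xi=0$. For
\[
g'(z,y)=\im h(z)\,\re\bigl(y\cdot\overline{\dot y_\xi(z)}\bigr)
\]
we obtain
\[
\re\langle\Lambda_{g'}\xi,h\,d\pi_{v_0}\rangle=-\int\chi\,(\im h)^2\,|\dot y_\xi|^2\,\sigma<0 .
\]
Thus $\Lambda_{g'}$ maps an element of $\ker\Lambda_g$ outside the range of $\Lambda_g$. For small $\tau\ne0$ the map $\Lambda_{g+\tau g'}$ therefore has larger rank, a contradiction.

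\medskip
\noindent\textbf{Step~4} (The zero set):
By Step~3, the sets $Z_\mu=\{o_\mu'=0\}$ form a smooth family of submanifolds of dimension $m+1$ near $v_0$, with $v_0\in Z_0$. By Step~2, the restriction of $Q$ to $Z_\mu$ has a nondegenerate minimum near $v_0$. Its value is $O(\mu^2)$, because $Z_\mu$ passes within distance $O(\mu)$ of $v_0$.

For small $\mu>0$ this value is less than $\mu\int\chi\,\sigma$. By \eqref{eq:square} and the Morse lemma with parameters, $o_\mu$ is then transverse to the zero section over a fixed small closed ball $\mathcal D\subset\W$ about $v_0$. Its zero set in $\mathcal D$ is an $m$-sphere contained in the interior. We fix such a $\mu$.

\medskip
\noindent\textbf{Step~5} (Realization by compatible structures):
The infinitesimal variations of $J$ among compatible structures are the endomorphisms $\dot J$ that are antilinear and symmetric for the metric $\omega(\cdot,J\cdot)$. Identify the normal bundle $\pi^*K$ of $S$ with $TS^\perp$. Then $T=-2f_\mu\,\theta\circ J$ is an antilinear map $TS\to TS^\perp$, and $T+T^*$ is antilinear and symmetric. Extend it off $S$ to a variation $\dot J$ with compact support in $G$. The structures $J_t=J\exp(-tJ\dot J)$ are compatible and have derivative $\dot J$ at $t=0$.

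Along $\W$ the kernel of the linearized equation in the slice is $T\W$, and its cokernel is $\Ob$. We apply the Lyapunov--Schmidt reduction, as in the usual obstruction bundle argument \cite[Section~7.2]{MS}. It gives sections $\kappa_t$ of $\Ob$ over $\mathcal D$, smooth in $(t,v)$, whose zeros correspond to the $J_t$-holomorphic spheres of the slice in a tubular neighborhood of $\mathcal D$. Transverse zeros correspond to regular spheres. Moreover,
\[
\kappa_0=0\qquad\text{and}\qquad\partial_t\kappa_t(v)\big|_{t=0}=\bigl[\tfrac12\dot J\circ J\circ dv\bigr]=o_\mu(v),
\]
since only the normal component contributes to the class in the cokernel.

Hence $\kappa_t/t\to o_\mu$ in $C^1(\mathcal D)$. By Step~4, for small $t\ne0$ the zero set of $\kappa_t$ is a transversally cut out $m$-sphere in the interior of $\mathcal D$. The corresponding curves are close to $v_0$ and therefore simple. They form a compact and open subset of $\M_{d[L]}(J_t)$, which is the required spherical component.

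\medskip
\noindent\textbf{Step~6} (Based maps):
We replace $W_d$ by $\{v\in W_d:v(\infty)=p\}$. Since $H^1(v^*TS\otimes\OO(-\infty))=0$, this is a manifold of complex dimension $(c+2)d$, whose tangent space is the kernel of the constrained operator. Two point conditions now suffice for the slice. The obstruction space becomes $H^1(\pi_v^*K\otimes\OO(-\infty))$, of complex dimension $2d$. Thus $m=2(cd-2)>0$.

The dual of the new obstruction space consists of the sections of $T^*\St\otimes\pi_v^*TL$ with at most a simple pole at $\infty$. It still contains $d\pi_v$, and \eqref{eq:pairing} is unchanged because $f_\mu$ vanishes near $p$. Steps~2--5 now apply as written.
\end{proof}

\appendix

\section{A retraction lemma}

The next lemma replaces Ehresmann's theorem for spaces that are only known to be products locally. Stronger results of this kind are due to Siebenmann \cite{Siebenmann}.

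\begin{lemma}\label{lem:retract}
Let $\overline M$ be a compact metric space, let $\tau\colon\overline M\to[0,1]$ be continuous, and let $M\subset\overline M$. Suppose that every point has an open neighborhood homeomorphic to a product $I\times U$, with $I$ open in $[0,1]$, in which $\tau$ is the first projection and $M$ corresponds to $I\times U'$ for some $U'\subset U$. Then $M\cap\tau^{-1}(0)$ and $M\cap\tau^{-1}(1)$ are deformation retracts of $M$.
\end{lemma}

\begin{proof}
Fix $t_0\in[0,1]$. Choose finitely many charts $I_i\times U_i$, $i=1,\dots,k$, with $t_0\in I_i$, and compactly supported continuous functions $\rho_i\colon U_i\to[0,1]$, such that the open sets
\[
G_i=I_i\times\operatorname{int}\{\rho_i=1\}
\]
cover $\tau^{-1}(t_0)$. By compactness there is $\delta>0$ such that, whenever $\tau(x)$ is close enough to $t_0$, the $\delta$-ball about $x$ lies in one of the $G_i$.

Let $I$ be a closed interval in a small neighborhood of $t_0$, and let $t_1\in I$. For $r\in[0,1]$ define a map of $\tau^{-1}(I)$ to itself by
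\[
h_i^r(t,x)=\bigl(t+r\rho_i(x)(t_1-t),\,x\bigr)
\]
in the $i$-th chart, and by the identity elsewhere. These homotopies are continuous, preserve $M$, and fix $\tau^{-1}(t_1)$ pointwise. If the neighborhood of $t_0$ is small, each of them moves points by less than $\delta/k$.

Apply $h_1^1,\dots,h_k^1$ in this order. A point whose $\delta$-ball lies in $G_i$ is still in $G_i$ after the first $i-1$ maps. It is then sent into $\tau^{-1}(t_1)$ by $h_i^1$, and stays there. So $M\cap\tau^{-1}(t_1)$ is a strong deformation retract of $M\cap\tau^{-1}(I)$.

Finally, subdivide $[0,1]$ into finitely many such intervals. Retracting each to its left endpoint, starting from the right, deforms $M$ onto $M\cap\tau^{-1}(0)$. The other endpoint is treated in the same way.
\end{proof}

\section{Insertion of the local model}

\begin{proof}[Proof of Lemma~\ref{lem:insert}]
The symplectic normal bundle of $L$ in $X$ is $J_0$-invariant, of rank $n-1$ and degree $c-2$. As a smooth complex bundle it is therefore isomorphic to $Y\to L$. We transfer its Hermitian metric to $Y$. The form
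\[
\omega_Y=\pi^*(\omega|_L)+\tfrac i2\,\partial\dbar\,|\cdot|^2
\]
is K\"ahler near the zero section, and the induced isomorphism $TY|_L\to TX|_L$ is complex-linear and symplectic. By the symplectic neighborhood theorem \cite{Weinstein}, this isomorphism is the differential of a symplectomorphism between neighborhoods of $L$. With this identification, $J_Y$ is $\omega$-compatible and equals $J_0$ along $L$.

Near $L$ we can thus write $J_Y=J_0\exp H$, where $H$ is symmetric and antilinear with respect to $J_0$, and $|H|\le C\dist(\cdot,L)$. Let $\beta_r$ be a cut-off function that equals one near $L$, is supported within distance $r$ of $L$, and satisfies $|d\beta_r|\le C/r$. The structure $J_0\exp(\beta_rH)$ is compatible and equals $J_Y$ near $L$. Its distance from $J_0$ is $O(r)$ in $C^0$ and $O(1)$ in $C^1$, hence $O(r^{1-\alpha})$ in $C^{0,\alpha}$.
\end{proof}

\end{document}
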